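\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newenvironment{proof}{\noindent\textbf{Proof.}\ }{\hfill$\blacksquare$\medskip}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\it #1 step:}}

\def\Ga{\Gamma}
\def\ga{\gamma}
\def\f{\varphi}
\def\eps{\varepsilon}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\QQ{\mathbb Q}
\def\AA{\mathbb A}
\def\bH{\mathbf H}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cD{\mathcal D}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\Nrd{\mathop{\rm Nrd}\nolimits}
\def\Ttr{{\rm (T$_{\rm tr}$)}}

\begin{document}

\title{Operator-algebraic superrigidity\\ for all higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
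\maketitle

\begin{abstract}
Let $\Ga$ be an irreducible lattice in a semisimple group of rank at least two over local fields of any characteristic. Let $\pi:\Ga\to U(M)$ be a homomorphism whose image generates a finite factor $M$. We show that either
\begin{itemize}
\item[(i)] $M$ is finite dimensional, or
\item[(ii)] $\pi$ extends to the group von Neumann algebra $L(\Ga)$.
\end{itemize}
This proves the character rigidity conjecture of Connes, which was open for cocompact lattices in products of rank one groups. The new ingredient is a uniform spectral gap for the representations of $\Ga$ in finite von Neumann algebras.

As another application, $\Ga$ has Property $(\tau)$ with respect to all its subgroups of finite index, with no assumption on the congruence kernel.
\end{abstract}

\section{Introduction}

Margulis' superrigidity theorem says, roughly, that the unbounded linear representations of a higher rank lattice come from the ambient group. Connes proposed an analogue for operator algebras (see \cite[p.~86]{Jones}). In it, the target is the unitary group $U(M)$ of a finite factor, and the ambient group is replaced by the von Neumann algebra $L(\Ga)$ of the regular representation. Bekka \cite{Bek07} proved this analogue for $SL_n(\ZZ)$, $n\geq3$. We prove it here in general.

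By a \emph{higher rank lattice} we mean an irreducible lattice $\Ga$ in a group $G$ of one of the following two kinds:
\begin{itemize}
\item a connected semisimple real Lie group of real rank at least $2$, with finite centre and no compact factor;
\item a finite product $\prod_i\mathbf G_i(k_i)$ with $\sum_i{\rm rank}_{k_i}\mathbf G_i\geq2$, where each $k_i$ is a local field and each $\mathbf G_i$ is a connected, isotropic, almost $k_i$-simple group.
\end{itemize}
The centre of $\Ga$ is finite and will be denoted by $C$.

\begin{theorem}\label{Thm-Super}
Let $\Ga$ be a higher rank lattice, $M$ a finite factor, and $\pi:\Ga\to U(M)$ a homomorphism with $\pi(\Ga)''=M$. Then either
\begin{itemize}
\item[(i)] $M$ is a matrix algebra, or
\item[(ii)] $\pi$ extends to a normal homomorphism of $L(\Ga)$ onto $M$, which is an isomorphism if $C$ is trivial.
\end{itemize}
\end{theorem}

This is a statement about characters. A \emph{trace} on $\Ga$ is a central positive definite function $\f$ with $\f(e)=1$, and a \emph{character} is an extreme point of the convex set of traces. The normalized character of an irreducible finite dimensional unitary representation is an example; we call such characters finite dimensional. Another example is the function $\widetilde\chi$ obtained by extending a unitary character $\chi$ of $C$ by zero.

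\begin{theorem}\label{Thm-Char}
Let $\f$ be a character of a higher rank lattice $\Ga$. Then either
\begin{itemize}
\item[(i)] $\f$ is finite dimensional, or
\item[(ii)] $\f=\widetilde\chi$ for a unitary character $\chi$ of $C$.
\end{itemize}
\end{theorem}

Many cases were known. After \cite{Bek07}, Peterson and Thom \cite{PT} treated $SL_2$ over rings of $S$-integers with infinitely many units. Work of Creutz and Peterson \cite{CP}, Peterson \cite{Pet}, Boutonnet and Houdayer \cite{BoH}, Bader, Boutonnet, Houdayer and Peterson \cite{BBHP}, and Bader, Boutonnet and Houdayer \cite{BBH} settled the case where some simple factor of $G$ has Kazhdan's Property (T). Dogon, Glasner, Gorfine, Hanany and Levit \cite{DGGHL} settled the non-uniform lattices in characteristic different from $2$. Recently, Machado and Yifrach \cite{MY} proved, for all higher rank lattices in real Lie groups, the Stuck--Zimmer conjecture on stabilizers, which is a consequence of character rigidity.

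Theorem~\ref{Thm-Char} is thus new when no factor of $G$ has Property (T) and either $\Ga$ is cocompact or the characteristic is $2$. The basic examples are the irreducible cocompact lattices in $SL_2(\RR)\times SL_2(\RR)$ and in $SL_2(\QQ_p)\times SL_2(\QQ_\ell)$.

By \cite{BBHP} and \cite{BBH}, a character which does not vanish off the centre generates an amenable factor. The problem is to exclude the hyperfinite factor of type $II_1$, and this is where Property (T) was used. We show that $\Ga$ always has the part of Property (T) which is needed.

A \emph{tracial representation} of $\Ga$ is a homomorphism $\pi:\Ga\to U(M)$, where $M$ is a von Neumann algebra with separable predual and with a faithful normal tracial state $\tau$. We let $\Ga$ act on $L^2(M)=L^2(M,\tau)$ by left multiplication. Say that $\Ga$ has \emph{Property \Ttr} if there are a finite set $\Sigma\subset\Ga$ and $\eps>0$ such that
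$$
\max_{\ga\in\Sigma}\|\pi(\ga)v-v\|_2\geq\eps\|v\|_2\qquad\text{for all}\quad v\in L^2(M),
$$
whenever $\pi$ is a tracial representation without non-zero invariant vectors.

\begin{theorem}\label{Thm-T}
Every higher rank lattice has Property \Ttr.
\end{theorem}

The idea of the proof is the following. Let $\Ga$ be a congruence lattice in $G=G_1\times G_2$. By Clozel's theorem and its analogue for function fields, $G_2$ has a spectral gap on $L^2(G/\Ga)$. Suppose that a vector $\xi$ of the representation of $G$ induced by $\pi$ is almost invariant under $G_2$. Then so are its translates by $G_1$. The square root of the $M$-valued Gram matrix of many such translates is a function on $G/\Ga$, in which $\pi$ no longer appears. This function is almost invariant under $G_2$ and its mean is close to $0$, which contradicts the spectral gap.

Playing one factor against the other goes back to Margulis' proof of the normal subgroup theorem, and translation of almost invariant vectors by the second factor is also used in \cite{MY}. The passage to products of translates is reminiscent of the tensor product principle of Burger and Sarnak \cite{BS}. Unlike \cite{MY}, we use neither stabilizers nor local spectral gap for dense subgroups.

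\begin{corollary}\label{Cor-Main}
Let $\Ga$ be a higher rank lattice.
\begin{itemize}
\item[(i)] The finite dimensional unitary representations of $\Ga$ without non-zero invariant vectors have a uniform spectral gap. In particular, $\Ga$ has Property $(\tau)$ with respect to the family of all its subgroups of finite index.
\item[(ii)] If $\f_1,\f_2,\dots$ are pairwise distinct characters of $\Ga$, then $\f_n(\ga)\to0$ for every $\ga\notin C$.
\item[(iii)] For an ergodic measure preserving action of $\Ga$ on a non-atomic standard probability space, almost every stabilizer is contained in $C$.
\end{itemize}
\end{corollary}

Statement (i) is Property (T;FD) of Lubotzky and Zimmer \cite{LZ}. It was known in the presence of a factor with Property (T), or of the congruence subgroup property; the latter is open for norm one groups of quaternion division algebras. Dogon and Vigdorovich \cite{DV} take (T;FD) as a hypothesis, and show that character rigidity is then equivalent to a robust form of it and to hyperfinite Hilbert--Schmidt stability. Statement (ii) extends results of Levit, Slutsky and Vigdorovich \cite{LSV}. Statement (iii) extends \cite{SZ}, \cite{DGGHL} and \cite{MY} to all higher rank lattices over local fields.

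Bekka used his theorem to show that the full $C^*$-algebra of $SL_n(\ZZ)$, $n\geq 3$, has no faithful trace, which answered a question of Kirchberg. We obtain the following counterpart.

\begin{corollary}\label{Cor-Kirch}
If a higher rank lattice $\Ga$ does not have Property {\rm (T)}, then $C^*(\Ga)$ has no faithful tracial state.
\end{corollary}

Sections~\ref{S:Factors} and~\ref{S:Arith} contain general facts and the results that we quote. Theorem~\ref{Thm-T} is proved in Sections~\ref{S:Red} and~\ref{S:Gap}, and Theorem~\ref{Thm-Char} in Section~\ref{S:Char}. Theorem~\ref{Thm-Super} and the corollaries are deduced in Sections~\ref{S:Super} and~\ref{S:Cor}. Section~\ref{S:Tau} supplies the automorphic spectral gap over function fields; it is not needed in characteristic zero.

\section{Tracial representations and characters}\label{S:Factors}

In this section $\Ga$ is any countable group. We refer to \cite{BH} for the background.

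Every trace $\f$ is of the form $\tau\circ\pi_\f$ for a tracial representation $\pi_\f:\Ga\to U(M_\f)$ with $\pi_\f(\Ga)''=M_\f$, and this representation is unique up to a trace preserving isomorphism. The trace $\f$ is a character if and only if $M_\f$ is a factor. The traces form a metrizable compact convex set, so each of them is an integral of characters.

Countable direct sums, tensor products and conjugates of tracial representations are tracial. Taking direct sums, we see that \Ttr\ holds if and only if every tracial representation with almost invariant vectors has a non-zero invariant vector. In testing this we may replace $M$ by $\pi(\Ga)''$.

A unitary representation $\rho$ is \emph{weakly mixing} if it has no non-zero finite dimensional subrepresentation or, equivalently, if $\rho\otimes\overline\rho$ has no non-zero invariant vector. This property is inherited by restrictions to subgroups of finite index, and by $\rho\otimes\rho'$ for any $\rho'$. We call a trace $\f$ weakly mixing if $\pi_\f$ is. A character is either finite dimensional or weakly mixing.

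\begin{lemma}\label{Lem-Perm}
Property \Ttr\ passes to subgroups of finite index. If $N$ is normal in $\Ga$ and both $N$ and $\Ga/N$ have \Ttr, then so does $\Ga$. In particular, \Ttr\ is invariant under commensurability and passes to finite central extensions.
\end{lemma}

\begin{proof}
Let $\Ga_0$ have index $d$ in $\Ga$, and let $\pi_0:\Ga_0\to U(M)$ have almost invariant vectors but no non-zero invariant vector. The induced representation has the same two properties. It is given by monomial matrices in $M_d(M)$, and $L^2(M_d(M))$ is a multiple of it. This proves the first statement.

For the second, let $\pi$ be a tracial representation of $\Ga$ without non-zero invariant vectors, with $M=\pi(\Ga)''$. The projection $p$ onto the $N$-invariant vectors is central in $M$. There are no almost invariant vectors in $L^2(Mp)$, by \Ttr\ for $\Ga/N$, and none in $L^2(M(1-p))$, by \Ttr\ for $N$.
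\end{proof}

Parts (i) and (ii) of the next lemma are familiar for Kazhdan groups; compare \cite{BBHP} and \cite{LSV}.

\begin{lemma}\label{Lem-Cons}
Assume that $\Ga$ has Property \Ttr.
\begin{itemize}
\item[(i)] If $\f$ is a character and $M_\f$ is amenable, then $\f$ is finite dimensional.
\item[(ii)] The pointwise limit of a sequence of pairwise distinct characters is weakly mixing.
\item[(iii)] There are only countably many finite dimensional characters.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The algebra of bounded operators on $L^2(M_\f)$ has a state which is invariant under conjugation by $\pi_\f(\Ga)$. By \cite[Theorem~5.1]{Bek90}, the tracial representation $\pi_\f\otimes\overline{\pi_\f}$ has almost invariant vectors. It therefore has a non-zero invariant vector, so $\f$ is not weakly mixing.

(ii) For a trace $\f$, put $m(\f)=\tau(p)$, where $p\in M_\f$ is the projection onto the invariant vectors. With $\Sigma$ and $\eps$ as in the definition of \Ttr, let
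$$
\nu=\frac1{4|\Sigma|}\sum_{\ga\in\Sigma}(2+\ga+\ga^{-1})\in\mathbb C[\Ga],\qquad \delta=\frac{\eps^2}{4|\Sigma|}.
$$
Then $\pi_\f(\nu)p=p$, and $0\leq\pi_\f(\nu)\leq1-\delta$ on the range of $1-p$. Hence $|\f(\nu^k)-m(\f)|\leq(1-\delta)^k$ for all $\f$ and $k$, so that $m$ is continuous.

Let $\f$ be the limit of pairwise distinct characters $\f_n$, and let $\sigma$ be a finite dimensional character. We have $m(\f_n\overline\sigma)=0$ unless $\f_n=\sigma$. Hence $m(\f\overline\sigma)=0$, which means that $\pi_\f$ does not contain the irreducible representation with character $\sigma$.

(iii) By (ii), the finite dimensional characters are isolated points of the separable metrizable space of characters.
\end{proof}

\section{Arithmetic groups}\label{S:Arith}

Let $K$ be a global field with ring of ad\`eles $\AA$, and let $\bH$ be a connected, simply connected, absolutely almost simple $K$-group. Write $H_v=\bH(K_v)$ for a place $v$, and
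$$Y=\bH(\AA)/\bH(K).$$
This space carries an invariant probability measure. The notation $L^2_0$ refers to functions of mean zero.

Let $S$ be a finite non-empty set of places at which $\bH$ is isotropic, and assume that $H_u$ is compact for every archimedean place $u\notin S$. Put $H_S=\prod_{v\in S}H_v$, and choose a compact open subgroup $J^S$ of the group of adelic points away from $S$. Then
$$\Lambda=\bH(K)\cap(H_S\times J^S)$$
is a lattice in $H_S$. We call it a \emph{congruence lattice}, and say that it has higher rank if $\sum_{v\in S}{\rm rank}_{K_v}\bH\geq2$.

By strong approximation \cite[Section~II.6]{Mar}, $H_v\bH(K)$ is dense in $\bH(\AA)$ whenever $\bH$ is isotropic at $v$. Such an $H_v$ is therefore ergodic on $Y$. Moreover, $H_S/\Lambda=J^S\backslash Y$, and $\Lambda$ has dense image in every proper subproduct of $H_S$.

We shall use two classical facts about a higher rank lattice $\Ga$.
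\begin{itemize}
\item[(A)] Every non-trivial conjugacy class of $\Ga/C$ is infinite. This follows from the Borel density theorem \cite[Section~II.4]{Mar}.
\item[(B)] Some subgroup of finite index of $\Ga/C$ is isomorphic to a subgroup of finite index of a congruence lattice of higher rank. This is the arithmeticity theorem \cite[Chapter~IX]{Mar}; for positive characteristic see also \cite{Ven} and \cite{Rag}.
\end{itemize}

The next result is the half of character rigidity that was already known.

\begin{theorem}[{\cite[Theorem A]{BBHP}, \cite[Theorem B]{BBH}}]\label{Thm-BBH}
Let $\Lambda_0$ be a subgroup of finite index of a congruence lattice of higher rank, and let $\f$ be a character of $\Lambda_0$. Then either $\f$ vanishes outside the amenable radical of $\Lambda_0$, or $M_\f$ is amenable.
\end{theorem}

We also need the spectral gap of the automorphic representation.

\begin{theorem}\label{Thm-Tau}
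If $\bH$ is isotropic at $v$, then the representation of $H_v$ on $L^2_0(Y)$ does not have almost invariant vectors.
\end{theorem}

For number fields this is Clozel's theorem \cite{Clo}; it is stated in this form, with another proof, in \cite{EMMV}. Function fields were treated by Mohammadi and Tamam \cite{MT}, who work with groups admitting no non-standard isogeny. In order to have no restriction on the type or the characteristic, we give a proof for function fields in Section~\ref{S:Tau}.

\section{Proof of Theorem~\ref{Thm-T}: A preliminary reduction}\label{S:Red}

We shall prove the following general statement.

\begin{theorem}\label{Thm-Prod}
Let $\Ga$ be a lattice in a product $G=G_1\times G_2$ of second countable locally compact groups. Assume that
\begin{itemize}
\item[(a)] every continuous central positive definite function on $G_1$ or on $G_2$ is constant;
\item[(b)] the image of $\Ga$ in $G_2$ is dense;
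\item[(c)] $G_2$ does not have almost invariant vectors in $L^2_0(G/\Ga)$.
\end{itemize}
Then $\Ga$ has Property \Ttr.
\end{theorem}

Let us check that this implies Theorem~\ref{Thm-T}. By (B) and Lemma~\ref{Lem-Perm}, it is enough to consider a congruence lattice $\Lambda\subset H_S$ of higher rank. If $S$ has one element, then $\Lambda$ has Property (T) \cite[Sections~1.6 and~1.7]{BHV}. Otherwise, pick $v\in S$ and put $G_2=H_v$ and $G_1=H_{S\setminus\{v\}}$. Condition (b) follows from strong approximation, and (c) from Theorem~\ref{Thm-Tau}.

As for (a), each $H_u$ with $u\in S$ is generated by the unipotent radicals of its proper parabolic subgroups \cite[Section~I.2]{Mar}. An element $g$ of such a radical has conjugates which tend to $e$. So $\psi(g)=\psi(e)$ for every continuous central positive definite function $\psi$. The elements with this property form a subgroup, and (a) follows.

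\medskip
From now until the end of Section~\ref{S:Gap}, we work under the assumptions of Theorem~\ref{Thm-Prod}. We give $\Omega=G/\Ga$ its invariant probability measure and choose a Borel fundamental domain $\cD\subset G$. We fix a tracial representation $\pi:\Ga\to U(M)$ without non-zero invariant vectors.

The induced representation of $G$ acts by $(g\xi)(x)=\xi(g^{-1}x)$ on the Hilbert space $\cH$ of measurable maps $\xi:G\to L^2(M)$ such that
$$
\xi(x\ga)=\pi(\ga)^{-1}\xi(x)\quad(\ga\in\Ga),\qquad\|\xi\|^2=\int_\Omega\|\xi(x)\|_2^2\,dx<\infty.
$$
In the same way, $G\times G$ acts on the Hilbert space $\cL$ of measurable maps $\Theta:G\times G\to L^2(M)$ such that
$$
\Theta(x\ga,y\ga')=\pi(\ga)^{-1}\Theta(x,y)\pi(\ga'),\qquad\|\Theta\|^2=\iint_{\Omega\times\Omega}\|\Theta(x,y)\|_2^2\,dx\,dy<\infty.
$$

The first lemma uses the standard device of continuous vectors, as in \cite{CP}.

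\begin{lemma}\label{Lem-H}
There is no non-zero $G_1$-invariant vector in $\cH$.
\end{lemma}

\begin{proof}
Write $\ga_2$ for the image of $\ga\in\Ga$ in $G_2$. Let $V$ be the set of those $v\in L^2(M)$ for which $\pi(\ga)v\to v$ as $\ga_2\to e$. It is a closed subspace, invariant under $\pi(\Ga)$ and under right multiplication by $M$. So $V=pL^2(M)$ for a projection $p\in M$ commuting with $\pi(\Ga)$.

The function $\ga\mapsto\tau(\pi(\ga)p)=\langle\pi(\ga)p,p\rangle$ is central and positive definite. Since $p\in V$, it is a uniformly continuous function of $\ga_2$. By (b), it extends to a continuous central positive definite function on $G_2$, and by (a) it is constant. Thus $p$ is an invariant vector, so $p=0$ and $V=\{0\}$.

Suppose now that $\xi\in\cH$ is non-zero and $G_1$-invariant. After a convolution with a suitable function in $C_c(G)$, we may assume that $\xi$ is continuous. Then $\xi(x)$ depends only on the $G_2$-component of $x$, and $\pi(\ga)\xi(x)=\xi(x\ga_2^{-1})$. Hence all the values of $\xi$ lie in $V$, a contradiction.
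\end{proof}

\begin{lemma}\label{Lem-L}
No non-zero vector of $\cL$ is invariant under the diagonal subgroup $\{(a,a):a\in G_1\}$.
\end{lemma}

\begin{proof}
Let $\Theta$ be invariant under this subgroup. The continuous positive definite function $g\mapsto\langle(g,e)\Theta,\Theta\rangle$ on $G_1$ is central, because
$$(aga^{-1},e)=(a,a)(g,e)(a,a)^{-1}.$$
By (a) it is constant, so $\Theta$ is invariant under $G_1\times\{e\}$. Restricting the second variable to $\cD$ identifies $\cL$, as a representation of $G\times\{e\}$, with $L^2(\cD)\otimes\cH$. Lemma~\ref{Lem-H} gives $\Theta=0$.
\end{proof}

\section{Proof of Theorem~\ref{Thm-T}: The spectral gap}\label{S:Gap}

We recall the inequality of Araki and Yamagami \cite{AY}, with its proof. As usual, $|X|=(X^*X)^{1/2}$.

\begin{lemma}\label{Lem-AY}
In a von Neumann algebra with a finite faithful normal trace $\Tr$, any two elements $X,X'$ satisfy
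$\big\||X|-|X'|\big\|_2\leq\sqrt2\,\|X-X'\|_2$.
\end{lemma}

\begin{proof}
If $R$ and $R'$ are self-adjoint, then
$$\Tr(|R||R'|)-\Tr(RR')=2\Tr(R_+R'_-+R_-R'_+)\geq0,$$
whence $\||R|-|R'|\|_2\leq\|R-R'\|_2$. Apply this to
$R=\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$, for which $|R|={\rm diag}(|X^*|,|X|)$, and to the matrix $R'$ formed in the same way from $X'$.
\end{proof}

A representation and its countably infinite multiple are weakly equivalent. So, by (c), there are a compact set $Q\subset G_2$ and $\kappa>0$ such that
\begin{equation}\label{E:base}
\sup_{s\in Q}\|sF-F\|\geq\kappa\,\Big\|F-\int_\Omega F\Big\|
\end{equation}
for every square integrable function $F$ on $\Omega$ with values in a separable Hilbert space. Here $(sF)(x)=F(s^{-1}x)$. The set $Q$ and the number $\kappa$ do not depend on $\pi$.

The following proposition is the heart of the paper.

\begin{proposition}\label{Pro-Gap}
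For every $\xi\in\cH$, we have
$$\sup_{s\in Q}\|s\xi-\xi\|\geq\frac\kappa{\sqrt2}\,\|\xi\|.$$
\end{proposition}

\begin{proof}
By density, we may assume that $\xi$ takes its values in $M$ and is bounded in operator norm. Fix $\eta>0$.

\step{First} We choose the translates. The map $\Theta(x,y)=\xi(x)\xi(y)^*$ belongs to $\cL$. Consider the closed convex hull of its orbit under the diagonal copy of $G_1$. The vector of least norm in this set is invariant, so it is $0$ by Lemma~\ref{Lem-L}. Hence there are $a_1,\dots,a_N\in G_1$, not necessarily distinct, such that
$$
\Theta_N(x,y)=\frac1N\sum_{i=1}^N(a_i\xi)(x)\,(a_i\xi)(y)^*
$$
satisfies $\|\Theta_N\|\leq\eta$.

\step{Second} We construct a function on $\Omega$. Give $M_N(M)$ the non-normalized trace $\Tr(T)=\sum_i\tau(T_{ii})$. For $x\in G$, let $X(x)\in M_N(M)$ be the matrix with first row
$$
N^{-1/2}\big((a_1\xi)(x),\dots,(a_N\xi)(x)\big)
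$$
and with all other rows equal to zero. Put
$$F(x)=|X(x)|.$$
Since $X(x\ga)=\pi(\ga)^{-1}X(x)$, we have $F(x\ga)=F(x)$. So $F$ is a function on $\Omega$ with values in $L^2(M_N(M),\Tr)$. It is measurable by Lemma~\ref{Lem-AY}, and
\begin{equation}\label{E:norm}
\|F\|^2=\frac1N\sum_i\|a_i\xi\|^2=\|\xi\|^2.
\end{equation}
An element $s\in G_2$ commutes with every $a_i$. Therefore, by Lemma~\ref{Lem-AY},
\begin{align}
\|sF-F\|^2&\leq2\int_\Omega\|X(s^{-1}x)-X(x)\|_2^2\,dx\notag\\
&=\frac2N\sum_i\|a_i(s\xi-\xi)\|^2=2\|s\xi-\xi\|^2.\label{E:move}
\end{align}

\step{Third} We show that the mean of $F$ is small. The support projection $p(x)$ of $F(x)$ is equivalent to the range projection of $X(x)$. As $X(x)$ has only one non-zero row, $\Tr p(x)\leq1$. By the Cauchy--Schwarz inequality,
$$
\Tr\big(F(x)F(y)\big)=\Tr\big(p(x)F(x)F(y)\big)\leq\|F(x)F(y)\|_2.
$$
On the other hand,
$$
\|F(x)F(y)\|_2^2=\Tr\big(X(x)^*X(x)X(y)^*X(y)\big)=\|X(x)X(y)^*\|_2^2.
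$$
All entries of $X(x)X(y)^*$ vanish except the upper left one, which is $\Theta_N(x,y)$. It follows that
\begin{equation}\label{E:mean}
\Big\|\int_\Omega F\Big\|_2^2=\iint\Tr\big(F(x)F(y)\big)\,dx\,dy\leq\iint\|\Theta_N(x,y)\|_2\,dx\,dy\leq\eta.
\end{equation}

\medskip
Combining (\ref{E:base}), (\ref{E:norm}), (\ref{E:move}) and (\ref{E:mean}), we obtain
$$
2\sup_{s\in Q}\|s\xi-\xi\|^2\geq\kappa^2\Big(\|F\|^2-\Big\|\int_\Omega F\Big\|_2^2\Big)\geq\kappa^2(\|\xi\|^2-\eta).
$$
Since $\eta$ is arbitrary, the proposition is proved.
\end{proof}

It remains to return from $G$ to $\Ga$. Put $\delta=\kappa^2/32$, and choose a relatively compact Borel set $\cD_0\subset\cD$ of measure at least $1-\delta$. The set
$$\Sigma=\Ga\cap\cD_0^{-1}Q^{-1}\cD_0$$
is finite and independent of $\pi$. Given a unit vector $v\in L^2(M)$, define $\xi\in\cH$ by $\xi(x\ga)=\pi(\ga)^{-1}v$ for $x\in\cD$ and $\ga\in\Ga$.

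Let $s\in Q$. For all $x\in\cD$ outside a set of measure at most $2\delta$, we have $x\in\cD_0$ and $s^{-1}x\in\cD_0\ga$ for some $\ga\in\Ga$. Such a $\ga$ lies in $\Sigma$. Hence
$$
\frac{\kappa^2}2\leq\sup_{s\in Q}\|s\xi-\xi\|^2\leq\max_{\ga\in\Sigma}\|\pi(\ga)v-v\|_2^2+8\delta .
$$
So \Ttr\ holds with $\eps=\kappa/2$. This proves Theorem~\ref{Thm-Prod}, and with it Theorem~\ref{Thm-T}.\hfill$\blacksquare$

\section{Proof of Theorem~\ref{Thm-Char}}\label{S:Char}

We prove a statement which also covers decomposable traces. Its second and third steps are standard; compare \cite{Bek07} and \cite[Section~4]{DGGHL}.

\begin{proposition}\label{Pro-WM}
Every weakly mixing trace on a higher rank lattice $\Ga$ vanishes outside $C$.
\end{proposition}

\begin{proof}
By (B), the group $\overline\Ga=\Ga/C$ has a normal subgroup $\Lambda_0$ of finite index which is isomorphic to a subgroup of finite index of a congruence lattice of higher rank.

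\step{First} We claim that $\delta_e$ is the only weakly mixing trace on $\Lambda_0$.

By (A), the centre of $\Lambda_0$ is trivial. By Margulis' normal subgroup theorem \cite[Chapter~VIII]{Mar}, its non-trivial normal subgroups have finite index, so they are not amenable. Thus the amenable radical of $\Lambda_0$ is trivial. The group $\Lambda_0$ has \Ttr, by Theorem~\ref{Thm-T} and Lemma~\ref{Lem-Perm}. Theorem~\ref{Thm-BBH} and Lemma~\ref{Lem-Cons} now show that its characters are $\delta_e$ and countably many finite dimensional characters $\sigma_i$. So every trace is a convex combination $t\delta_e+\sum_it_i\sigma_i$. If the trace is weakly mixing, all the $t_i$ are zero.

\step{Second} We claim that $\delta_e$ is the only weakly mixing trace on $\overline\Ga$.

Let $\psi$ be such a trace and let $\ga\neq e$. The restriction of $\psi$ to $\Lambda_0$ is weakly mixing, hence equal to $\delta_e$. By (A), the element $\ga$ has infinitely many distinct conjugates $\ga_1,\ga_2,\dots$ under $\Lambda_0$. They all lie in $\ga\Lambda_0$, so the vectors $\pi_\psi(\ga_i)$ are orthonormal in $L^2(M_\psi)$. Each of them has inner product $\psi(\ga)$ with the vector $1$. Bessel's inequality gives $\psi(\ga)=0$.

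\step{Third} Let $\f$ be a weakly mixing trace on $\Ga$. Cutting by the spectral projections of $\pi_\f(C)$, which are central, we may assume that $\pi_\f(C)$ consists of scalars. Then $|\f|^2$ is a trace on $\overline\Ga$. It is a coefficient of $\pi_\f\otimes\overline{\pi_\f}$, so it is weakly mixing. By the second step, $\f$ vanishes outside $C$.
\end{proof}

Let now $\f$ be a character of $\Ga$ which is not finite dimensional. It is weakly mixing, so it vanishes outside $C$. Since $M_\f$ is a factor, $\pi_\f$ is given on $C$ by a unitary character $\chi$. Thus $\f=\widetilde\chi$, and Theorem~\ref{Thm-Char} is proved.\hfill$\blacksquare$

\begin{remark}
For a character $\f$, the group $\pi_\f(C)$ is always scalar, and the third step does not use the finiteness of $C$. So Theorem~\ref{Thm-Char} also holds for irreducible lattices in connected semisimple Lie groups with infinite centre, without compact factors and of real rank at least $2$.
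\end{remark}

\section{Deducing Theorem~\ref{Thm-Super} from Theorem~\ref{Thm-Char}}\label{S:Super}

Let $\tau$ be the trace of $M$, and assume that $M$ is infinite dimensional. The character $\tau\circ\pi$ is not finite dimensional, so it equals $\widetilde\chi$ for some $\chi$. Let $\lambda$ be the regular representation of $\Ga$ and $\tau_\Ga$ the canonical trace of $L(\Ga)$. The element
$$p=\frac1{|C|}\sum_{z\in C}\overline{\chi(z)}\,\lambda(z)$$
is a central projection of $L(\Ga)$, and $\tau_\Ga(\lambda(\ga)p)/\tau_\Ga(p)=\widetilde\chi(\ga)$ for all $\ga\in\Ga$. By uniqueness of the tracial representation attached to a trace, $\lambda(\ga)p\mapsto\pi(\ga)$ extends to an isomorphism $L(\Ga)p\to M$. Composing it with $x\mapsto xp$ gives the required homomorphism. If $C$ is trivial, then $p=1$.\hfill$\blacksquare$

\section{Finite quotients, stabilizers and faithful traces}\label{S:Cor}

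\noindent\textbf{Proof of Corollary~\ref{Cor-Main}.}
(i) If $\pi:\Ga\to U(d)$ is a representation, then $L^2(M_d(\mathbb C))$ is the sum of $d$ copies of $\pi$. So Theorem~\ref{Thm-T} applies to $\pi$. For Property $(\tau)$, take for $\pi$ the representations $\ell^2_0(\Ga/\Ga_0)$, with $\Ga_0$ of finite index.

(ii) By Lemma~\ref{Lem-Cons}, the limit of any convergent subsequence of $(\f_n)$ is weakly mixing. By Proposition~\ref{Pro-WM}, it vanishes outside $C$.

(iii) Let $(Z,\mu)$ be the probability space. Almost every orbit is infinite, so the representation $\int_Z^\oplus\ell^2(\Ga z)\,d\mu(z)$ is weakly mixing. The trace $\ga\mapsto\mu(\{z:\ga z=z\})$ is one of its coefficients, and Proposition~\ref{Pro-WM} applies.\hfill$\blacksquare$

\medskip
\noindent\textbf{Proof of Corollary~\ref{Cor-Kirch}.}
Suppose that $\f$ is a faithful tracial state on $C^*(\Ga)$. Then every unitary representation of $\Ga$ is weakly contained in $\pi_\f$. Let $\pi'$ be the restriction of $\pi_\f$ to the orthogonal complement of the invariant vectors. Every non-trivial irreducible representation is weakly contained in $\pi'$. By Theorem~\ref{Thm-T}, the trivial representation is not. So the trivial representation is isolated in the unitary dual, and $\Ga$ has Property (T).\hfill$\blacksquare$

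\section{The automorphic spectral gap over function fields}\label{S:Tau}

We prove Theorem~\ref{Thm-Tau} when $K$ is a function field. For groups of type $A_1$ we quote the Ramanujan--Petersson conjecture. For the other groups we follow the strategy of \cite{EMMV} and \cite{MT}, which transfers the spectral gap from a place where Property (T) holds.

Let $f:Y\to[-1,1]$ be a function of mean zero which is invariant under a compact open subgroup $J=\prod_uJ_u$ of $\bH(\AA)$. The multiples of such functions are dense in the real part of $L_0^2(Y)$. Put
$$\psi(g)=\int_Yf(y)f(gy)\,dy,\qquad g\in\bH(\AA).$$
As $H_v$ is not amenable, it carries a symmetric, compactly supported probability measure $\mu$ whose convolution operator on $L^2(H_v)$ has norm at most some $\lambda_0<1$. It suffices to find $\lambda<1$, independent of $f$, such that
\begin{equation}\label{E:goal}
\Big|\int_{H_v}\psi\,d\mu\Big|\leq\lambda\,\psi(e).
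\end{equation}
Indeed, the self-adjoint operator defined by $\mu$ on $L^2_0(Y)$ then has norm at most $\lambda$.

\subsection*{Groups of type $A_1$}

Here $\bH=SL_1(B)$ for a quaternion algebra $B$, possibly split, and $H_v=SL_2(K_v)$. By averaging, we may assume that $\mu$ is invariant under conjugation by $GL_2(\mathcal O_v)$. Fix an id\`ele $z$ of non-zero degree and let $\widetilde Y=B_\AA^\times/B^\times z^\ZZ$.

In $L^2(\widetilde Y)$, the orthogonal complement of the functions of the reduced norm is a tempered representation of $GL_2(K_v)$. For the discrete spectrum this follows from the Jacquet--Langlands correspondence \cite{JL} and the Ramanujan--Petersson conjecture (\cite{Dri}, \cite[Th\'eor\`eme~VI.10]{Laf}). The continuous spectrum, present when $B$ is split, consists of unitary principal series.

Choose a compact open subgroup $\widetilde J$ of $B_\AA^\times$, with $v$-component in $GL_2(\mathcal O_v)$, so small that $\widetilde J\cap\bH(\AA)\subset J$ and $\Nrd(\widetilde J)\cap K^\times=\{1\}$. We view $Y$ as a subset of $\widetilde Y$. If $j\in\widetilde J$ maps a point of $Y$ into $Y$, then, taking reduced norms, we find $j\in J$. So we may define $\widetilde f(jy)=f(y)$ on the open set $\widetilde JY$, and $\widetilde f=0$ elsewhere. This function is orthogonal to the functions of the reduced norm. For a suitable normalization of the measure on $\widetilde Y$,
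$$\langle s\widetilde f,\widetilde f\rangle=\int_{\widetilde J}\psi(j^{-1}sj)\,dj\qquad(s\in H_v).$$
Integrating against $\mu$ and using temperedness, we get (\ref{E:goal}) with $\lambda=\lambda_0$.

\subsection*{Groups of absolute rank at least two}

Choose a place $w\neq v$ at which $\bH$ splits. The group $W=H_w$ has Property (T). Let $q$ be the order of the residue field at $w$, and let $\|\cdot\|$ be the maximum norm on matrices over $K_w$. Embed $\bH$ in $SL_n$ over $K_w$ in such a way that a split maximal torus is diagonal and $W_0=W\cap SL_n(\mathcal O_w)$ is the corresponding hyperspecial subgroup. For $t\geq1$, the group
$$W_t=\{g\in W:\|g-1\|\leq q^{-t}\}$$
is normal in $W_0$, of index at most $q^{n^2t}$. Note that $\|g^{-1}\|\leq\|g\|^{n-1}$ for $g\in W$. We have the Cartan decomposition $W=W_0T^+W_0$, where $T^+$ is the finitely generated monoid of dominant cocharacters evaluated at a uniformizer.

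The following estimate is well known. We include a proof that is valid in every characteristic.

\begin{lemma}\label{Lem-Decay}
There are $c,\alpha>0$ such that, for every unitary representation $\rho$ of $W$ without non-zero invariant vectors and all $W_t$-invariant vectors $\phi,\phi'$,
$$|\langle\rho(g)\phi,\phi'\rangle|\leq c\,q^{n^2t}\,\|g\|^{-\alpha}\,\|\phi\|\,\|\phi'\|\qquad(g\in W).$$
\end{lemma}

\begin{proof}
Let $I\subset W_0$ be the standard Iwahori subgroup, and $P$ the projection onto the $I$-invariant vectors. The map $a\mapsto P\rho(a)P$ is multiplicative on $T^+$. Let $a\neq1$ be one of the generators of $T^+$. For large $k$, the groups $I$ and $a^{-k}Ia^k$ generate an unbounded open subgroup, which is $W$ by a theorem of Tits \cite{Pra}. Their union is then a Kazhdan set, so $\|P\rho(a^k)P\|$ is bounded away from $1$, uniformly in $\rho$. With the Cartan decomposition, this gives constants $c,\alpha$ such that the coefficients of $W_0$-invariant unit vectors are at most $c^2\|g\|^{-2\alpha}$.

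The group $W$ has no non-trivial finite dimensional unitary representation, so this bound also applies to $\rho\otimes\overline\rho$. Use it for the $W_0$-invariant vector $\sum_{k\in W_0/W_t}\rho(k)\phi\otimes\overline{\rho(k)\phi}$ and the similar vector built from $\phi'$. The resulting coefficient is a sum of non-negative terms, one of which is $|\langle\rho(g)\phi,\phi'\rangle|^2$.
\end{proof}

Write $J=J^w\times J_w$, where we may assume that $J_w=W_\ell$ for some $\ell$. For $s\in H_v$, let $D(s)$ be the number of cosets of $J_v$ in $J_vsJ_v$. Below, $c_f$ denotes constants which may depend on $f$ and $J$. All other constants, including those implied by the notation $O(\cdot)$, are independent of $f$, $J$ and $s$.

\begin{lemma}\label{Lem-Shear}
There is $\beta>0$ such that $|\psi(s)|\leq c_fD(s)^{-\beta}$ for all $s\in H_v$.
\end{lemma}

\begin{proof}
Write $D=D(s)$ and $J_vsJ_v=\bigsqcup_{i=1}^DJ_vs_i$. For $b\in W$ we have $\psi(bs_i)=\psi(bs)$. Since $W$ is ergodic on $Y$, Lemma~\ref{Lem-Decay} gives
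\begin{equation}\label{E:far}
|\psi(bs)|\leq c_f\|b\|^{-\alpha}.
\end{equation}
Fix $a\in T^+$ with $a\neq1$, and put $A=\|a\|\,\|a^{-1}\|$. Let $r\geq\ell$ be a sufficiently large integer, and put $t=(2n+1)r$. We shall show that, if $D$ is large compared with $q^r$, then $\psi(s)$ is close to $\psi(bs)$ for some $b$ with $\|b\|\geq q^r$.

\step{First} We define good points. For $b\in W$ with $\|b\|\leq q^{2r}$, the function
$$F_{i,b}(y)=f(y)f(bs_iy)$$
has mean $\psi(bs)$ and depends only on the coset $W_rb$. It is $W_t$-invariant, because $bW_tb^{-1}\subset W_r$. There are $q^{O(r)}$ such cosets $W_rb$. For $j\geq0$ and $k_0\in W_0$, put
$$E_{i,b,j,k_0}(y)=\int_{W_t}F_{i,b}(a^jkk_0y)\,dk-\psi(bs),$$
where $dk$ has total mass $1$. This depends on $k_0$ only through $W_tk_0$. By Lemma~\ref{Lem-Decay}, its $L^2$-norm is at most $q^{O(r)-\alpha j}$.

Say that $y$ is \emph{$i$-good} if $|E_{i,b,j,k_0}(y)|\leq q^{-r}$ for all $b$ and $k_0$ as above and all $j\geq c_1r$. By Chebyshev's inequality, the other points form a set of measure at most $\sum_{j\geq c_1r}q^{O(r)-2\alpha j}$. We fix $c_1$ so that this is at most $1/4$.

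\step{Second} We find two nearby points. Fix an integer $c_2$ with $q^{c_2}\geq A^{c_1}$, and a compact set $Y_0\subset Y$ of measure at least $3/4$. By averaging over $Y$, there is a point $y$ such that, for at least $D/2$ indices $i$, the point $y$ is $i$-good and $s_iy\in Y_0$. The set $Y_0$ is covered by at most $c_fq^{n^2c_2r}$ orbits of $J^w\times W_{c_2r}$. Assume from now on that
\begin{equation}\label{E:D}
D>2c_fq^{n^2c_2r}.
\end{equation}
Then two of these indices, say $i\neq i'$, satisfy
$$s_{i'}y=hzs_iy\qquad\text{with}\quad h\in W_{c_2r},\ z\in J^w.$$
We have $h\neq1$. Otherwise $s_{i'}^{-1}zs_i$ would be conjugate to an element of $\bH(K)$ with trivial $w$-component. It would then be trivial, and $J_vs_i=J_vs_{i'}$. As $r$ is large and the centre of $W$ is finite, $h$ is not central.

\step{Third} We move the two points apart. Put
$$\Phi_j(k)=a^jkhk^{-1}a^{-j},\qquad m_j=\max_{k\in W_0}\|\Phi_j(k)\|.$$
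The elements $g$ for which $(a^jga^{-j})_{j\geq0}$ is bounded form a proper parabolic subgroup. This subgroup cannot contain all the $W_0$-conjugates of the non-central element $h$, because $W_0$ is Zariski dense. So $(m_j)$ is unbounded.

Let $j$ be the least index with $m_j\geq q^r$. We have $m_j\leq Am_{j-1}\leq Aq^r$. Also $m_j\leq\max(1,A^j\|h-1\|)$, which forces $j\geq c_1r$. Choose $k_0\in W_0$ such that $b=\Phi_j(k_0)$ has norm $m_j$. Thus $q^r\leq\|b\|\leq q^{2r}$.

The entries of $\Phi_j(k)$ are polynomials of degree at most $n$ in the entries of $k$. On the finite dimensional space of such functions on $W_0$, the Lipschitz constant is at most a constant $c_3$ times the supremum norm. Hence, for $k\in W_t$ and $r$ large,
$$\|\Phi_j(kk_0)b^{-1}-1\|\leq c_3\,q^{-t}m_j^{\,n}\leq q^{-r}.$$
In other words, $ghg^{-1}\in W_rb$ for all $g\in a^jW_tk_0$. For such $g$, the invariance of $f$ under $J^w\times W_r$ gives
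$$f(s_{i'}gy)=f(ghzs_iy)=f(ghg^{-1}s_igy)=f(bs_igy),$$
that is, $F_{i',1}(gy)=F_{i,b}(gy)$. We average this identity over $g$. Since $y$ is both $i$-good and $i'$-good, we get
$$|\psi(s)-\psi(bs)|\leq2q^{-r}.$$

By (\ref{E:far}), it follows that $|\psi(s)|\leq c_fq^{-\min(1,\alpha)r}$ whenever $r$ is large and (\ref{E:D}) holds. Taking the largest $r$ allowed by (\ref{E:D}) proves the lemma, with $\beta=\min(1,\alpha)/(n^2c_2)$; bounded values of $D$ are absorbed in $c_f$.
\end{proof}

We can now prove (\ref{E:goal}). The Haar measure of $J_vsJ_v$ is proportional to $D(s)$. By the Cartan decomposition of $H_v$, the number of double cosets grows polynomially with the length, while $D(s)$ grows exponentially. Fix an integer $m$ with $4m\beta>1$. By Lemma~\ref{Lem-Shear}, the positive definite function $\psi^{2m}$ is square integrable on $H_v$. By Godement's theorem \cite[13.8.6]{Dix}, it is a diagonal coefficient of the regular representation. Hence, by Jensen's inequality,
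$$
\Big|\int\psi\,d\mu\Big|\leq\Big(\int\psi^{2m}\,d\mu\Big)^{1/2m}\leq\lambda_0^{1/2m}\,\psi(e).
$$
As $m$ does not depend on $f$, this completes the proof of Theorem~\ref{Thm-Tau}.\hfill$\blacksquare$

\end{document}
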